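\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\def\N{{\mathbb{N}}}
\def\Z{{\mathbb{Z}}}
\def\Zh{{\widehat{\mathbb{Z}}}}
\def\F{{\widehat{F}}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\title{Undecidability of equations in free profinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $F$ be a free group of finite rank at least two and $\F$ its profinite completion. We prove that no algorithm decides whether a finite system of equations with coefficients in $F$ has a solution in $\F$. Thus Makanin's theorem fails for free profinite groups, and the positive $\forall\exists$-theory of finite groups is undecidable. We deduce this from a profinite version of the Davis--Putnam--Robinson--Matiyasevich theorem: if $\Zh$ is identified with the closed subgroup generated by a basis element, then a subset of $\Zh^k$ is Diophantine in $\F$ if and only if it is effectively closed. The undecidability extends to the profinite completion of every finitely generated large group.
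\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about systems of equations over a free group that can be solved in all of its finite quotients. Let $F=F_n$ be the free group with basis $a_1,\ldots,a_n$, $n\geq 2$, and let $\F=\F_n$ be its profinite completion. A system is solvable in every finite quotient of $F$ exactly when it is solvable in $\F$. We prove that this property is undecidable. Equivalently, one cannot decide whether a sentence
$$
\forall a,b\ \exists x_1,\ldots,x_k\ \big(w_1(a,b,\bar x)=1\wedge\ldots\wedge w_s(a,b,\bar x)=1\big)
$$
holds in all finite groups.

The reason is that equations over $\F$ have great expressive power. A projection of the solution set of a finite system is always {\em effectively closed}: its complement is a recursively enumerable union of basic open sets. We prove the converse for subsets of $\Zh^k$, where $\Zh$ is identified with the closure of $\langle a_1\rangle$. More generally, every effectively closed subset of $\F_{n-1}^{\,k}$ is the intersection of $\F_{n-1}^{\,k}$ with such a projection (Theorem \ref{th:DPRM}). This is a counterpart of the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}. Its consequences are collected in Section \ref{se:results}. Among them, the existential theory of $\F$ with constants is $\Sigma^0_2$-complete, and some solvable system has no computable solution.

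In 1982 Makanin proved that solvability of equations in $F$ is decidable \cite{Mak1}, and he soon extended this to the existential and positive theories \cite{Mak2}. Comerford asked whether an equation with no solution in $F$ must already fail in a finite quotient \cite[Problem (E3)]{BMS}. In 1999 Coulbois and Khelif showed that it need not \cite{CK}. So solvability in $\F$ is a different problem from the one Makanin solved, and to our knowledge its decidability has remained open. For other work on the first order theories of profinite groups see \cite{JL,NST}.

Kharlampovich and Myasnikov have studied the same questions for other free objects. In \cite{KM1} they interpreted arithmetic in free Lie algebras of characteristic zero, compared these algebras with free groups and free pro-$p$ groups, and raised the Diophantine problem for them. They proved that equations are undecidable in free associative algebras \cite{KM3} and in free Lie algebras of rank at least three \cite{KM2}. Our theorem puts free profinite groups on the side of the algebras. We use their description of the action of scalars by equations, which goes back to Mal'cev \cite{Mal}. Here, however, the ring of scalars is $\Zh$, whose theory is decidable, so undecidability has to come from elsewhere.

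The closest earlier results concern finite quotients of finitely presented groups. In 1981 Slobodskoi proved that the universal theory of finite groups is undecidable \cite{Slo}; the sentences there involve negation in an essential way. In 2015 Bridson and Wilton proved that one cannot decide whether a finitely presented group has a non-trivial finite quotient \cite{BW}. In other words, one cannot decide whether given words generate a free profinite group as a closed normal subgroup. Our main step is to express this normal generation by a finite system of equations (Theorem \ref{th:normal}). The second step is a version of the Bridson--Wilton theorem with profinite parameters (Proposition \ref{pr:encoding}), which we prove directly.

The obstacle to the main step is that a system of equations can mention only boundedly many conjugates of an element, whereas boundedly many $3$-cycles do not generate a large alternating group. We overcome it by taking $2$-parts of elements. Multiplying a long cycle of odd length by a double transposition can give a permutation of $2$-power order, so a small change in an element can make a very large change in its $2$-part. In $\F$ the $2$-part is a profinite power, and suitable profinite powers can be described by equations. One application of this device serves all finite simple groups at once, and theorems of Nikolov and Segal \cite{NS1,NS2} then take care of arbitrary finite groups. The proof depends on the classification of finite simple groups.

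Three questions are left open. Is every effectively closed subset of $\F^k$ Diophantine? Is solvability of a single equation in $\F$ decidable? Is solvability of systems decidable in a non-abelian free pro-$p$ group? Our method says nothing about the last one, since normal generation in a pro-$p$ group is visible in the Frattini quotient.

\section{Normal generation}

\subsection{Diophantine sets and scalars}

We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. In a profinite group, generation is meant topologically, and $G'$ and $\gamma_3(G)$ denote the closed second and third terms of the lower central series. The power $g^\lambda$ is defined for every $\lambda\in\Zh$. Let $\varepsilon\in\Zh=\prod_p\Z_p$ have coordinate $1$ at $p=2$ and $0$ at all odd primes. In a finite group $g^\varepsilon$ is the $2$-part of $g$.

Throughout this section $\F=\F_n$ with $n\geq2$. An {\em equation} over $\F$ has the form $w(\bar x,a_1,\ldots,a_n)=1$, where $w$ is an ordinary group word. A subset of $\F^k$ is {\em Diophantine} if it is a projection of the solution set of a finite system of equations. Diophantine conditions are closed under conjunction, existential quantification and substitution of words. By compactness, a system (even one with parameters from $\F$) is solvable in $\F$ if and only if it is solvable in $\F/M$ for each open normal subgroup $M$.

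\begin{lemma}\label{le:basic}
The following hold in $\F$.
\begin{itemize}
\item[1)] The subgroups $\F'$ and $\gamma_3(\F)$ are Diophantine.
\item[2)] If $g\in a_i\F'$, then the centralizer of $g$ is $\{g^\lambda\mid\lambda\in\Zh\}$.
\item[3)] The set of $k$-tuples that generate $\F$ modulo $\F'$ is Diophantine.
\end{itemize}
\end{lemma}
\begin{proof}
By \cite[Theorem 1.2]{NS1} the words $[x_1,x_2]$ and $[[x_1,x_2],x_3]$ have bounded width in finite $n$-generator groups. With compactness this gives 1).

To prove 2), let $x$ commute with $g$. Closed abelian subgroups of $\F$ are projective, hence procyclic (see \cite[Chapter 7]{RZ}). The homomorphism $\F\to\Zh$ that sends $a_i$ to $1$ and the other generators to $0$ maps the procyclic group generated by $g$ and $x$ onto $\Zh$. It is therefore injective on this group. So $x=g^\lambda$, where $\lambda$ is the image of $x$.

For 3) we follow the treatment of scalars in \cite{KM1,KM2}. We have $\F/\F'=\Zh^n$ and $\F'/\gamma_3(\F)=\bigwedge^2\Zh^n$, and the commutator induces the exterior product. Consider the following conditions on $r,y,x_1,x_2$, with congruences modulo $\gamma_3(\F)$:
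$$
[x_1,a_1]=[x_2,a_2]=1,\qquad [x_1,a_2]\equiv[a_1,x_2],\qquad [y,a_j]\equiv[r,x_j]\quad(j=1,2).
$$
The two equalities and the first congruence say that $x_1=a_1^\lambda$ and $x_2=a_2^\lambda$ for one and the same $\lambda$. The remaining congruences say, in additive notation, that $(y-\lambda r)\wedge a_j=0$ for $j=1,2$, that is, $y=\lambda r$ in $\Zh^n$. Hence the relation $y\in r^{\Zh}\F'$ is Diophantine. Finally, $r_1,\ldots,r_k$ generate $\F$ modulo $\F'$ if and only if each $a_j$ is a product $y_1\cdots y_k$ with $y_i\in r_i^{\Zh}\F'$.
\end{proof}

\subsection{Normal generation in finite simple groups}

For an element $y$ and a tuple $\bar y=(y_1,\ldots,y_k)$ in a group $G$ put
$$
K(y)=\{(y^{-1})^uy^v\mid u,v\in G\},\qquad K_f(\bar y)=\big(K(y_1)\cdots K(y_k)\big)^f,
$$
where products and powers are those of subsets. These sets contain $1$ and are closed under conjugation and inversion. They lie in $G'$ and in the normal closure of $\bar y$. Also $K(y)=K(y^{-1})=K(y^u)$, and
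\begin{equation}\label{eq:K}
w\in K_f(\bar y)\ \Longrightarrow\ K(w)\subseteq K_{2f}(\bar y).
\end{equation}

We use two known facts about a non-abelian finite simple group $S$ and an element $1\neq\rho\in S$. Both apply because $K(\rho)$ is a normal subset with at least $|\rho^S|$ elements.
\begin{itemize}
\item[a)] There is an absolute constant $c_0$ such that $K_f(\rho)=S$ for all $f\geq c_0\log|S|/\log|\rho^S|$ (Liebeck and Shalev \cite[Theorem 1.1]{LS}).
\item[b)] If $S$ is of Lie type, then $K_f(\rho)=S$ for some $f$ bounded in terms of the rank of $S$ (Lawther and Liebeck \cite{LL}).
\end{itemize}
We regard $S$ as a subgroup of $\Aut(S)$.

\begin{lemma}\label{le:simple}
There is an absolute constant $c$ with the following property. Let $S$ be a non-abelian finite simple group, $1\neq\rho\in S$ and $\alpha\in\Aut(S)$. Then there are $g\in\alpha S$ and $\tau\in K_c(\rho)$ such that the element $z=g^{-\varepsilon}(g\tau)^\varepsilon$ of $S$ satisfies $K_c(\rho,z)=S$. Here the sets $K_c$ are formed in $S$.
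\end{lemma}
\begin{proof}
For any finite list of groups, and by b) for groups of Lie type of bounded rank, we may take $g=\alpha$ and $\tau=1$. So we assume that $d\geq64$ and that $S$ is either $\Alt(d)$ or a classical group with natural module $V$ of dimension $d$ over $\mathbb F_q$.

In the classical case $S$ is the quotient of $I(V)'$ by its scalars. Here $I(V)$ is $\GL(V)$ (the {\em linear case}) or the isometry group of a non-degenerate unitary, symplectic or quadratic form. We may assume that the polarization of a quadratic form is non-degenerate. For a non-degenerate subspace $W$ we embed $I(W)$ in $I(V)$ by letting it act trivially on $W^\perp$; in the linear case a specified complement takes the place of $W^\perp$. The standard facts on these groups used below are in \cite[Chapter 2]{KL}.

Let $\ell$ be the power of $2$ with $d/8\leq\ell<d/4$, and put $m=\ell+2$. We embed $A=\Alt(m)$ in $S$. If $S=\Alt(d)$, let $A$ act on the first $m$ points. In the linear case write $V=\langle e_1,\ldots,e_m\rangle\oplus V_0$. In the other cases write
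$$
V=\langle e_1,f_1\rangle\perp\ldots\perp\langle e_m,f_m\rangle\perp V_0
$$
with hyperbolic pairs $e_i,f_i$. Note that $\dim V_0\geq28$. Let $\SL_m(q)$ act naturally on the span of the $e_i$, dually on the span of the $f_i$, and trivially on $V_0$. This group is perfect and contains no scalar on $V$ other than $1$, so it embeds in $S$. Let $A$ be its subgroup of even permutation matrices. In $A$ put
$$
z=(1\ 2\ \ldots\ \ell)(\ell+1\ \ \ell+2),\qquad \tau=(1\ 2)(\ell+1\ \ \ell+2),\qquad\sigma=z\tau .
$$
Then $\sigma$ is a cycle of odd length $\ell-1$, while $\sigma\tau=z$ has order $\ell$.

\medskip
{\em Step 1: $z=g^{-\varepsilon}(g\tau)^\varepsilon$ for some $g\in\alpha S$.} It suffices to find $\beta\in\alpha S$ that centralizes $A$. Indeed, for $g=\beta\sigma$ we then get $g^\varepsilon=\beta^\varepsilon$ and $(g\tau)^\varepsilon=(\beta z)^\varepsilon=\beta^\varepsilon z$.

If $S=\Alt(d)$, take for $\beta$ the identity or the transposition of the last two points. Suppose $V$ carries a form. Since $d\geq64$, the automorphism $\alpha$ is induced by a semilinear similarity $\gamma$ of $V$, with multiplier $\delta$, say. The vectors $e_i\gamma,\ \delta^{-1}(f_i\gamma)$ again form mutually orthogonal hyperbolic pairs. By Witt's theorem some $s\in I(V)$ sends them to $e_i,f_i$. As $I(V)=I(V)'I(V_0)$, we can choose $s\in I(V)'$. Now $\gamma s$ fixes each $e_i$, multiplies each $f_i$ by $\delta$, and preserves $V_0$. So it commutes with $A$ and induces the required $\beta$.

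In the linear case $\alpha$ is induced by a semilinear map $\gamma$, possibly preceded by the inverse transpose. The inverse transpose, taken in a basis made of the $e_i$ and a basis of $V_0$, centralizes $A$. As before, there is $s\in\SL(V)$ such that $\gamma s$ fixes each $e_i$ and preserves $V_0$. This gives $\beta$.

\medskip
{\em Step 2: $K_f(z)=S$ for a bounded $f$.} By a) we have to bound $\log|S|/\log|z^S|$. The centralizer of $z$ in $\Sym(m)$ has order $2\ell$. So in the alternating case $|z^S|\geq m!/(4\ell)$ and $|S|\leq(8m)!$, which gives a bound.

In the classical case, $\langle z\rangle$ has $m+4$ orbits on $\{1,\ldots,m\}^2$, so exactly $q^{m+4}$ matrices of size $m$ commute with $z$. Since $|\SL_m(q)|\geq q^{m^2-2}$ and $m\geq10$, we obtain $|z^S|\geq q^{m^2-m-6}\geq q^{m^2/2}$. On the other hand $|S|\leq q^{d^2}\leq q^{64m^2}$.

\medskip
{\em Step 3: $\tau\in K_f(\rho)$ for a bounded $f$.} The conjugates of $\rho$ generate $S$. Replacing $\rho$ by one of them, we may assume that $\rho'=[\rho,\tau]\neq1$. Note that $\rho'\in K(\rho)$. Let $A_0\leq A$ be the alternating group on $\{1,2,3,\ell+1,\ell+2\}$. Then $\tau=[\tau_1,\tau_2]$ for some $\tau_1,\tau_2\in A_0$, and $\rho'=(\tau^{-1})^\rho\tau$ lies in $\langle A_0,A_0^\rho\rangle$.

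We claim that $A_0$ and $A_0^\rho$ lie in a quasisimple subgroup $X$ of bounded degree or rank in which $\rho'$ is not central. If $S=\Alt(d)$, take the alternating group on ten points that include the supports of $A_0$ and $A_0^\rho$.

In the classical case, lift $\rho$ to $I(V)'$. The space $[V,A_0]+[V,A_0^\rho]$ has dimension at most $16$. If there is a form, choose a non-degenerate subspace $W$ containing this space, with $10\leq\dim W\leq32$. Both groups then act trivially on $W^\perp$. In the linear case their common fixed space has codimension at most $8$, so we can choose $W$ with the same bounds together with a complement fixed pointwise by both groups. Being perfect, $A_0$ and $A_0^\rho$ lie in the quasisimple group $X=I(W)'$, which embeds in $S$. The rank of $\rho'-1$ is at most $8$, so $\rho'$ fixes a non-zero vector of $W$. As $\rho'\neq1$, it is not scalar on $W$, and the claim follows.

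By b), or by finiteness when $X=\Alt(10)$, there is a central element $\zeta$ of $X$ with $\tau_1\zeta\in K_{f}(\rho')$ for a bounded $f$. Then $\tau=[\tau_1\zeta,\tau_2]\in K(\tau_1\zeta)$, and (\ref{eq:K}) gives $\tau\in K_{4f}(\rho)$.

\medskip
The three steps together prove the lemma.
\end{proof}

\subsection{Normal generation in finite groups}

For a finite group $G$ let $G_0$ be the intersection of the normal subgroups $T$ for which $G/T$ is almost simple. If there are none, in particular if $G$ is solvable, then $G_0=G$.

\begin{theorem}[Nikolov and Segal \cite{NS2}]\label{th:NS}
For all $n,k$ there is $f$ with the following property. Let $G$ be a finite $n$-generator group and $\bar y$ a $k$-tuple such that $G=G_0\langle\bar y\rangle=G'\langle\bar y\rangle$. Then:
\begin{itemize}
\item[1)] $G$ is generated by at most $f$ conjugates of entries of $\bar y$;
\item[2)] $G'=K_f(\bar y)$.
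\end{itemize}
\end{theorem}

Part 1) is \cite[Theorem 1.1]{NS2}. By \cite[Theorem 1.2]{NS2}, if $g_1,\ldots,g_r$ is a symmetric generating set of a finite group $G$, then each element of $G'$ is a product of commutators $[h,g_i]$ whose number is bounded in terms of $r$. Applied to the generators from 1) and their inverses, this is part 2).

The next proposition removes the hypothesis on $G_0$, at the cost of one extra element.

\begin{prop}\label{pr:finite}
For all $n,k$ there is $f$ with the following property. Let $G$ be a finite $n$-generator group that is the normal closure of $\bar r=(r_1,\ldots,r_k)$, and let $a\in G$. Then there are $g\in aG'$ and $\tau\in K_f(\bar r)$ such that
$$
G'=K_f(\bar r,z),\qquad\text{where } z=g^{-\varepsilon}(g\tau)^\varepsilon .
$$
\end{prop}
\begin{proof}
In this proof ``bounded'' means bounded in terms of $n$ and $k$. Let $D$ be the last term of the derived series of $G$, and put $B=DG_0/G_0$. Outer automorphism groups of finite simple groups are solvable, so the image of $D$ in an almost simple quotient of $G$ is the socle. Thus $B$ is a subdirect product of these socles, and it projects isomorphically onto the product of some of them. The kernels of the projections are normal in $G/G_0$. Hence $B=S_1\times\ldots\times S_t$, where each $S_j$ is a non-abelian simple normal subgroup of $G/G_0$.

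We first work in $G/G_0$. The centralizer of $S_j$ is a proper normal subgroup, so for each $j$ some $r_{i(j)}$ does not centralize $S_j$. Choose $b_1,\ldots,b_k\in B$ so that the $j$-th component of $b_{i(j)}$ does not commute with $r_{i(j)}$, while the $j$-th components of the other $b_i$ are trivial. Then
$$
\rho=[r_1,b_1]\cdots[r_k,b_k]\in B\cap K_1(\bar r),
$$
and all components $\rho_j$ of $\rho$ are non-trivial.

Apply Lemma \ref{le:simple} to $S_j$, $\rho_j$ and the automorphism $\alpha_j$ induced by $a$. It gives elements $g_j=\alpha_js_j$ with $s_j\in S_j$, and $\tau_j,z_j\in S_j$. Choose $s\in D$ with image $(s_1,\ldots,s_t)$ and put $g=as\in aG'$. By (\ref{eq:K}) we can choose $\tau\in K_{2c}(\bar r)\subseteq G$ with image $(\tau_1,\ldots,\tau_t)$. The image of $z=g^{-\varepsilon}(g\tau)^\varepsilon$ lies in $B$, since that of $\tau$ does. It induces the automorphism $z_j$ on $S_j$, so it equals $(z_1,\ldots,z_t)$. As $K_c(\rho_j,z_j)=S_j$ for all $j$, we conclude that
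\begin{equation}\label{eq:D}
D\subseteq K_{2c}(\bar r,z)\,G_0 .
\end{equation}

Since $\bar r$ normally generates $G$, we have $G=G'\langle\bar r\rangle$. Apply part 1) of Theorem \ref{th:NS} to the solvable group $G/D$. It gives a tuple $\bar y$ of boundedly many conjugates of the $r_i$ such that $G=D\langle\bar y\rangle$. As $G$ has $n$ generators, $G=\langle\bar y,d_1,\ldots,d_n\rangle$ for some $d_i\in D$. By (\ref{eq:D}) each $d_i$ is congruent modulo $G_0$ to some $d_i'\in K_{2c}(\bar r,z)$.

The tuple $(\bar y,d_1',\ldots,d_n')$ generates $G$ modulo $G_0$, and also modulo $G'$ because $D\leq G'$. By part 2) of Theorem \ref{th:NS}, $G'=K_{f'}(\bar y,d_1',\ldots,d_n')$ for a bounded $f'$. Now (\ref{eq:K}) gives $G'=K_f(\bar r,z)$ for a bounded $f\geq2c$.
\end{proof}

\subsection{Definability of normal generation}

\begin{theorem}\label{th:normal}
Let $n\geq2$ and $k\geq1$. The set of $k$-tuples that generate $\F_n$ as a closed normal subgroup is Diophantine.
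\end{theorem}
\begin{proof}
Take $f$ from Proposition \ref{pr:finite}. Consider the following conditions on $\bar r\in\F^k$ and on auxiliary elements $g,\tau,u,v\in\F$:
\begin{itemize}
\item[1)] $\bar r$ generates $\F$ modulo $\F'$;
\item[2)] $g\in a_1\F'$ and $\tau\in K_f(\bar r)$;
\item[3)] $[u,g]=1$, $[v,g\tau]=1$ and $u^{-1}v\in\F'$;
\item[4)] $[a_i,a_j]\in K_f(\bar r,u^{-1}v)$ for all $i<j$.
\end{itemize}
They are Diophantine by Lemma \ref{le:basic} and the definition of $K_f$. Under 2), both $g$ and $g\tau$ lie in $a_1\F'$. So by the same lemma, 3) says precisely that $u=g^\lambda$ and $v=(g\tau)^\lambda$ for one and the same $\lambda\in\Zh$.

Let $N$ be the closed normal closure of $\bar r$. Suppose 1)--4) hold. Then $\tau\in N$, hence $u^{-1}v=g^{-\lambda}(g\tau)^\lambda\in N$. By 4), $\F'\leq N$, and by 1), $N=\F$.

Conversely, suppose $N=\F$. Then 1) holds. For an open normal subgroup $M$ let $Y_M$ be the set of pairs $(g,\tau)$ that satisfy 2) and for which 4) holds modulo $M$ with $u=g^\varepsilon$ and $v=(g\tau)^\varepsilon$. The set $Y_M$ is closed, and it is non-empty by Proposition \ref{pr:finite} applied to $\F/M$. Moreover $Y_{M\cap M'}\subseteq Y_M\cap Y_{M'}$. By compactness some pair lies in every $Y_M$. Since $K_f(\bar r,u^{-1}v)$ is closed, this pair gives a solution of 2)--4).
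\end{proof}

\section{Encoding of effectively closed sets}

Fix $m,k\geq1$. A group, or an associative ring with $1$, is {\em marked} if invertible elements $x_1,\ldots,x_m,y_1,\ldots,y_k$ are distinguished in it. An element of $\F_m$ can be evaluated at any $m$-tuple in a finite group, in particular at any $m$-tuple of units of a finite ring. Given $h=(h_1,\ldots,h_k)\in\F_m^{\,k}$, call a homomorphism $\varphi$ from a marked group or ring to a finite one {\em $h$-admissible} if
$$
\varphi(y_i)=h_i(\varphi(x_1),\ldots,\varphi(x_m)),\qquad i=1,\ldots,k .
$$
An element {\em survives at $h$} if it lies outside the kernel of some $h$-admissible homomorphism.

Let $F(\bar x,\bar y)$ be the free group on the marked elements. For a homomorphism $\psi$ of this group onto a finite group, let $O_\psi$ be the set of all $h$ for which $\psi$ is $h$-admissible. These sets form a base of the topology of $\F_m^{\,k}$. A set is {\em effectively closed} if its complement is the union of the $O_\psi$ over a recursively enumerable set of homomorphisms $\psi$. For $m=1$ this means that the complement in $\Zh^k$ is a recursively enumerable union of congruence classes.

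\subsection{Encoding in a ring}

The use of counter machines to control finite quotients goes back at least to \cite{Slo}. We run the machine on a vector in a finite module.

\begin{lemma}\label{le:machine}
Let $C$ be a proper effectively closed subset of $\F_m^{\,k}$. There are a finitely presented marked ring $R$ and an element $e\in R$ that survives at $h$ if and only if $h\notin C$.
\end{lemma}
\begin{proof}
Write the complement of $C$ as $\bigcup_{j\geq1}O_{\psi_j}$ for a computable sequence of epimorphisms $\psi_j\colon F(\bar x,\bar y)\to Q_j$.

\medskip
{\em The machine.} Let $z,c,s$ be new letters. Consider the finite alphabet of commands
$$
\mathrm{move}(u),\quad u\in\{x_i^{\pm1},\,y_i^{\pm1},\,c,\,1-s\},\qquad\qquad\mathrm{test}(u),\quad u\in\{sz,\,s(1-z)\}.
$$
For a word $w\in F(\bar x,\bar y)$, let $\mathrm{move}(w)$ stand for the moves by its letters, read from right to left. {\em Stage $j$} is the following list of commands, which can be computed from $j$:
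\begin{itemize}
\item[a)] $\mathrm{move}(c)$;
\item[b)] $\mathrm{move}(w)$, $\mathrm{test}(s(1-z))$, $\mathrm{move}(w^{-1})$, for each $w$ in a finite generating set of $\ker\psi_j$;
\item[c)] $\mathrm{move}(w)$, $\mathrm{test}(sz)$, $\mathrm{move}(w^{-1})$, for each $w$ in a set of representatives of the non-trivial cosets of $\ker\psi_j$;
\item[d)] $\mathrm{move}(1-s)$.
\end{itemize}
Counter machines compute all computable functions \cite{Min}. So there is a deterministic machine with counters $1,\ldots,\nu$ which, started in a state $q_0$ with all counters zero, prints the stages $1,2,\ldots$ in turn. Each of its finitely many states carries one instruction, of one of the four kinds in the table below.

\medskip
{\em The ring.} Let $R$ be the algebra over $\mathbb F_2$ with a generator $P_q$ for each state $q$, and with further generators divided into the blocks
$$
\{x_1,\ldots,x_m,y_1,\ldots,y_k,z\},\quad\{c,s\},\quad\{I_1,Z_1\},\ \ldots,\ \{I_\nu,Z_\nu\}.
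$$
We adjoin inverses of $x_i,y_i,c,I_i$. We require that $z,s,Z_i$ be idempotent and that generators from different blocks commute. Put $e=zsZ_1\cdots Z_\nu$. Write $uP_q\prec P_{q'}$ for the relation $P_{q'}uP_q=uP_q$; in any left module $V$ it implies $uP_qV\subseteq P_{q'}V$. The remaining relations are $P_{q_0}e=e$ and the following.

\begin{center}
\begin{tabular}{p{0.45\textwidth}|p{0.45\textwidth}}
instruction in state $q$ & relations\\ \hline
add $1$ to counter $i$, go to $q'$ & $I_iP_q\prec P_{q'}$, \quad $Z_iI_iP_q=0$\\[3pt]
if counter $i$ is zero go to $q'$; otherwise subtract $1$ from it and go to $q''$ & $Z_iP_q\prec P_{q'}$, \quad $I_i^{-1}(1-Z_i)P_q\prec P_{q''}$\\[3pt]
print $\mathrm{move}(u)$, go to $q'$ & $uP_q\prec P_{q'}$\\[3pt]
print $\mathrm{test}(u)$, go to $q'$ & $P_q\prec P_{q'}$, \quad $uP_q=0$
\end{tabular}
\end{center}

Suppose that after $t$ steps the machine is in state $q_t$ with counter values $n_1,\ldots,n_\nu$. Let $u_t\in R$ be the product of the moves printed so far, later moves standing on the left. For a vector $\xi$ in an $R$-module put
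$$
\xi_t=I_1^{n_1}\cdots I_\nu^{n_\nu}u_t\,\xi .
$$

\medskip
{\em Suppose $h\notin C$}, say $h\in O_{\psi_j}$. Let $L$ exceed all counter values that occur up to the end of stage $j$. Let $V$ be the $\mathbb F_2$-space with basis $Q_j\times\Z/j\times(\Z/L)^\nu$. The marked elements act on the first coordinate by left multiplication through $\psi_j$. The element $c$ adds $1$ to the second coordinate, and $I_i$ adds $1$ to the $i$-th of the remaining ones. The idempotents $z,s,Z_i$ fix the basis vectors whose corresponding coordinate is trivial and kill the others. Then $e$ is a projection onto the line through $\xi=(1,0,\ldots,0)$. Let $P_q$ be a projection onto the span of $\{\xi_t\mid q_t=q\}$.

The vector $\xi_t$ is a basis vector until the last move of stage $j$, and is zero from then on. While it is non-zero, its last $\nu$ coordinates are the counter values, which are less than $L$. Hence the relations for counters and moves hold. During the stages before $j$ we have $s\xi_t=0$ at each test. During stage $j$ the first coordinate of $\xi_t$ at a test is $\psi_j(w)$, which is trivial in b) and non-trivial in c). So the relations for tests hold as well. We obtain an $h$-admissible homomorphism $R\to\mathrm{End}(V)$ that does not kill $e$.

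\medskip
{\em Suppose $e$ survives at $h$.} Then there is a finite $R$-module $V$ with $eV\neq0$ on which each $y_i$ acts as $h_i(\bar x)$.

We claim that $\xi_t\in P_{q_t}V$ for all $\xi\in eV$ and all $t$. This follows by induction on $t$ from the relations, once we know that $Z_i\xi_t=\xi_t$ if $n_i=0$ and $Z_i\xi_t=0$ if $n_i>0$. The first equality holds because $Z_i\xi=\xi$ and different blocks commute. If $n_i>0$, then counter $i$ was raised to the value $n_i$ at some step $t'\leq t$. The induction hypothesis and the relation $Z_iI_iP_q=0$ give $Z_i\xi_{t'}=0$. Cancelling the powers of $I_l$, $l\neq i$, we get $Z_iI_i^{n_i}u_{t'}\xi=0$. The later moves commute with $Z_i$ and $I_i$, so $Z_i\xi_t=0$. This proves the claim. It follows that
\begin{equation}\label{eq:test}
uu_t\,eV=0\quad\text{whenever the instruction in state $q_t$ prints $\mathrm{test}(u)$.}
\end{equation}

Since $c$ has finite order on $V$ and $se=e$, there is a least $j\geq1$ such that $E=sc^jeV$ is non-zero. We have $E=zV_1$, where $V_1=sc^jsZ_1\cdots Z_\nu V$ is invariant under $z$ and $F(\bar x,\bar y)$. By the minimality of $j$, the moves $1-s$ in the earlier stages do not change $u_t\xi$ for $\xi\in eV$. So at the test belonging to a word $w$ in stage $j$ we have $u_t\xi=wc^j\xi$.

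Now (\ref{eq:test}) gives $(1-z)wE=0$ for the words $w$ in b), and $zwE=0$ for those in c). In the first case $wE=zwE\subseteq zV_1=E$. As $E$ is finite, it is invariant under $\ker\psi_j$. Therefore $zwE=0$ for every $w\notin\ker\psi_j$. Since $zE=E\neq0$, every word that acts trivially on $V$ lies in $\ker\psi_j$.

Choose a word $w_i(\bar x)$ that takes the same value as $h_i(\bar x)$ both in $Q_j$ and in $\GL(V)$. Then $y_i^{-1}w_i$ acts trivially on $V$, so $\psi_j(y_i)=\psi_j(w_i)$. Hence $h\in O_{\psi_j}$, and $h\notin C$.
\end{proof}

\subsection{Encoding in a group}

The next lemma passes from rings to groups and back. It uses two familiar devices, the Steinberg group and the fact that $w-1$ has large rank in a regular representation. The second is used for a similar purpose in \cite{KY}.

\begin{lemma}\label{le:transfer}
\begin{itemize}
\item[1)] Let $R$ be a finitely presented marked ring and $e\in R$. There are a finitely presented marked group $\Gamma$ and $w\in\Gamma$ such that $e$ and $w$ survive at the same tuples $h$. If $e=1$, then every $h$-admissible homomorphism of $\Gamma$ that kills $w$ is trivial.
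\item[2)] Let $\Gamma$ be a finitely presented marked group and $w\in\Gamma$. There is a finitely presented marked ring $R$ such that $w$ and $1\in R$ survive at the same tuples $h$.
\end{itemize}
\end{lemma}
\begin{proof}
To prove 1), recall that the Steinberg group $\St_4(R)$ has generators $t_{ij}(r)$, where $1\leq i\neq j\leq4$ and $r\in R$, and relations
$$
t_{ij}(r)t_{ij}(r')=t_{ij}(r+r'),\qquad [t_{ij}(r),t_{jl}(r')]=t_{il}(rr')\quad(i\neq l),
$$
$$
[t_{ij}(r),t_{i'j'}(r')]=1\quad(j\neq i',\ i\neq j').
$$
It is finitely presented whenever the ring $R$ is, by a theorem of Krsti\'c and McCool \cite{KMc}. For a unit $u$ put
$$
\Delta(u)=t_{12}(u)t_{21}(-u^{-1})t_{12}(u)\,t_{12}(-1)t_{21}(1)t_{12}(-1).
$$
The corresponding product of elementary matrices is $\mathrm{diag}(u,u^{-1},1,1)$. The elements $t_{12}(r)$ and $t_{21}(r)$ act by conjugation on $t_{13}(R)t_{23}(R)$ as the elementary matrices act on columns. Hence
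\begin{equation}\label{eq:Delta}
\Delta(u)\,t_{13}(r)\,\Delta(u)^{-1}=t_{13}(ur).
\end{equation}
Let
$$
\Gamma=\big\langle\,\St_4(R),\,y_1',\ldots,y_k'\ \big|\ y_i'\,t_{13}(1)\,(y_i')^{-1}=t_{13}(y_i),\ i=1,\ldots,k\,\big\rangle,
$$
marked by $x_i'=\Delta(x_i)$ and the $y_i'$. Put $w=t_{13}(e)$.

Let $R\to\bar R$ be $h$-admissible and non-zero on $e$. Map $\St_4(R)$ to $\GL_4(\bar R)$ by elementary matrices, and send $y_i'$ to the value of $h_i$ at the images of $x_1',\ldots,x_m'$. This value has the form $\mathrm{diag}(y_i,*,1,1)$, so the extra relations hold. We get an $h$-admissible homomorphism of $\Gamma$ that does not kill $w$.

Conversely, let $\varphi$ be an $h$-admissible homomorphism of $\Gamma$. The additive groups $J_{ij}=\{r\mid\varphi(t_{ij}(r))=1\}$ have finite index in $R$. They satisfy $J_{ij}R\subseteq J_{il}$ and $RJ_{jl}\subseteq J_{il}$ for distinct $i,j,l$. So they all equal one two-sided ideal $J$, and $\varphi(t_{13}(R))\cong R/J$. By (\ref{eq:Delta}), $\varphi(x_i')$ acts on this group as left multiplication by $x_i$. Therefore $\varphi(y_i')$ acts as left multiplication by $h_i(\bar x)$, and the extra relations give $y_i=h_i(\bar x)$ in $R/J$. Thus $R\to R/J$ is $h$-admissible, and it kills $e$ only if $\varphi(w)=1$. If $e=1$ and $\varphi(w)=1$, then $J=R$. In that case $\varphi$ kills $\St_4(R)$, and by admissibility it kills the $y_i'$ too.

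To prove 2), let $R$ be obtained from the group algebra $\mathbb F_2[\Gamma]$ by adjoining non-commuting generators $p_1,p_2,q_1,q_2$ subject to
$$
p_1(w-1)q_1+p_2(w-1)q_2=1 ,
$$
and keep the marking. An $h$-admissible homomorphism of $R$ to a non-zero ring restricts to an $h$-admissible homomorphism of $\Gamma$, and the relation shows that this does not kill $w$.

Conversely, let $\Gamma\to Q$ be $h$-admissible, and let the image of $w$ have order $o\geq2$. On $V=\mathbb F_2[Q]$ the operator $w-1$ has rank $(1-1/o)|Q|\geq\frac12\dim V$. So the identity of $V$ is a sum of two operators whose ranks do not exceed that of $w-1$. Each of them has the form $p(w-1)q$. This gives an $h$-admissible homomorphism $R\to\mathrm{End}(V)$.
\end{proof}

\begin{prop}\label{pr:encoding}
Let $C\subseteq\F_m^{\,k}$ be effectively closed. There is a finitely presented marked group that has a non-trivial $h$-admissible homomorphism if and only if $h\notin C$.
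\end{prop}
\begin{proof}
If $C=\F_m^{\,k}$, take the trivial group. Otherwise start with the pair $R,e$ from Lemma \ref{le:machine}. Apply part 1) of Lemma \ref{le:transfer}, then part 2), and then part 1) with $e=1$.
\end{proof}

\subsection{Diophantine definitions}

We regard $\F_{n-1}$ as the closed subgroup of $\F_n$ generated by $a_1,\ldots,a_{n-1}$.

\begin{theorem}\label{th:DPRM}
Let $n\geq2$ and $k\geq1$.
\begin{itemize}
\item[1)] A set $C\subseteq\F_{n-1}^{\,k}$ is effectively closed if and only if $C=D\cap\F_{n-1}^{\,k}$ for some Diophantine set $D\subseteq\F_n^{\,k}$.
\item[2)] A set $C\subseteq\Zh^k$ is effectively closed if and only if $\{(a_1^{\lambda_1},\ldots,a_1^{\lambda_k})\mid\bar\lambda\in C\}$ is Diophantine in $\F_n$.
\end{itemize}
\end{theorem}
\begin{proof}
A tuple lies outside a Diophantine set exactly when the defining system, with this tuple substituted, has no solution in some finite quotient. The finite quotients, and the tuples in them for which this happens, can be enumerated. This proves the ``if'' direction of both statements.

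Now put $m=n-1$, and let $C\subseteq\F_m^{\,k}$ be effectively closed. Let
$$
\Gamma=\langle b_1,\ldots,b_N\mid r_1,\ldots,r_s\rangle
$$
be the group from Proposition \ref{pr:encoding}. We may assume that $x_i=b_i$ for $i\leq m$. Let $v_i$ be a word in the generators that represents $y_i$. After adding generators, together with relators that kill them, we may also assume that $N=1+dm$ for some $d\geq1$.

Let $U$ be the kernel of the homomorphism $\F_n\to\Z/d$ that sends $a_n$ to $1$ and the other generators to $0$. It is a free profinite group of rank $N$, with the Schreier basis
$$
a_n^d,\qquad a_n^{-j}a_ia_n^j\quad(1\leq i\leq m,\ 0\leq j<d).
$$
Identify $b_1,\ldots,b_N$ with this basis in such a way that $b_i=a_i$ for $i\leq m$. The elements of $U$ are the products $u^du_1\cdots u_mu'$ with $u\in\F_n$, $[u_i,a_i]=1$ and $u'\in\F_n'$. So $U$ is Diophantine by Lemma \ref{le:basic}. Since the $b_i$ lie in $F_n$, every set that is Diophantine in $U$ with respect to this basis is Diophantine in $\F_n$.

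Let $D$ be the set of all $h\in U^k$ for which
$$
r_1,\ \ldots,\ r_s,\ v_1^{-1}h_1,\ \ldots,\ v_k^{-1}h_k
$$
generate $U$ as a closed normal subgroup of $U$. It is Diophantine by Theorem \ref{th:normal} applied to $U$. For $h\in\F_m^{\,k}$, the continuous homomorphisms from $U$ to finite groups that kill these elements correspond exactly to the $h$-admissible homomorphisms of $\Gamma$. All of them are trivial if and only if $h\in C$. Hence $D\cap\F_m^{\,k}=C$, which proves 1).

For 2), apply 1) to the preimage of $C$ under the retraction $\F_m^{\,k}\to\F_1^{\,k}=\Zh^k$, and add the equations $[h_i,a_1]=1$.
\end{proof}

\section{Results}\label{se:results}

In this section $n\geq2$ and $a=a_1$. We code natural numbers by the isolated points of the closed set
$$
T=\{0\}\cup\{j!\mid j\geq1\}\subseteq\Zh .
$$
The image of $T$ modulo any given integer is computable, so $T$ is effectively closed. For $j\geq1$ the congruence class $O_j=j!+(j+1)!\,\Zh$ meets $T$ only in $j!$.

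\begin{theorem}\label{th:main}
Solvability in $\F_n$ of finite systems of equations with coefficients in $F_n$ is undecidable. More precisely, it is $\Pi^0_1$-complete, and it remains so for the systems $\Sigma(a^t,\bar x)$, $t\in\N$, obtained from one fixed system $\Sigma(y,\bar x)$.
\end{theorem}
\begin{proof}
The unsolvable systems can be enumerated by searching through finite quotients, so the problem is $\Pi^0_1$. Let $A$ be a $\Pi^0_1$-complete set of positive integers. The set $C=T\setminus\bigcup_{j\notin A}O_j$ is effectively closed. By Theorem \ref{th:DPRM} there is a system $\Sigma(y,\bar x)$ such that $\Sigma(a^\lambda,\bar x)$ is solvable exactly for $\lambda\in C$. Then $\Sigma(a^{j!},\bar x)$ is solvable if and only if $j\in A$.
\end{proof}

\begin{cor}
No algorithm decides whether a sentence of the form
$$
\forall a_1,a_2\ \exists\bar x\ \bigwedge_i w_i(a_1,a_2,\bar x)=1
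$$
holds in all finite groups. In particular, the positive theory of the class of finite groups is undecidable.
\end{cor}
\begin{proof}
If the sentence holds in all finite groups, then the system is solvable in all finite quotients of $\F_2$, hence in $\F_2$. Conversely, any pair of elements of a finite group is the image of the basis under a homomorphism from $\F_2$, and this homomorphism carries solutions to solutions.
\end{proof}

Allowing inequations raises the complexity by exactly one level.

\begin{theorem}
For $A\subseteq\N$, the set $\{a^e\mid e\in A\}$ is definable in $\F_n$ by an existential formula with constants from $F_n$ if and only if $A$ is a $\Sigma^0_2$ set. The existential theory of $\F_n$ with these constants is $\Sigma^0_2$-complete.
\end{theorem}
\begin{proof}
By compactness, a finite system of equations and inequations is solvable in $\F_n$ if and only if some tuple in some finite quotient satisfies the inequations and lifts to a solution of the equations in every larger finite quotient. This is a $\Sigma^0_2$ condition, which gives both upper bounds.

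Now let $A=\{e\mid\exists i\ (e,i)\in B\}$, where $B\subseteq\N^2$ is a $\Pi^0_1$ set. Fix a computable bijection $j(e,i)$ from $\N^2$ to the positive integers, and put
$$
C=(\Zh\times\{0\})\cup\{(e,\,j(e,i)!)\mid(e,i)\in B\}.
$$
The complement of $C$ is the union of $\Zh\times(\Zh\setminus T)$, the sets $(\Zh\setminus\{e\})\times O_{j(e,i)}$ for all $(e,i)$, and the sets $\Zh\times O_{j(e,i)}$ for $(e,i)\notin B$. So $C$ is effectively closed, and the corresponding set $D\subseteq\F_n^{\,2}$ is Diophantine. The formula $\exists y\,(y\neq1\wedge(x,y)\in D)$ defines $\{a^e\mid e\in A\}$. Completeness follows by taking $A$ to be $\Sigma^0_2$-complete.
\end{proof}

Call an element of $\F_n$ {\em computable} if an algorithm finds its image in any given finite quotient. The example of Coulbois and Khelif shows that solutions in $\F_n$ cannot always be replaced by solutions in $F_n$. In fact they cannot always be replaced by computable ones.

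\begin{theorem}
There is a finite system of equations with coefficients in $F_n$ that is solvable in $\F_n$ but has no computable solution.
\end{theorem}
\begin{proof}
Let $A_0,A_1\subseteq\N$ be disjoint recursively enumerable sets that no recursive set separates, and let $p_0,p_1,\ldots$ be the primes. Let $C$ consist of all $\lambda\in\Zh$ such that $\lambda\equiv0\pmod{p_i}$ for $i\in A_0$ and $\lambda\equiv1\pmod{p_i}$ for $i\in A_1$. This set is non-empty and effectively closed. It has no computable element, since for such an element the set $\{i\mid\lambda\equiv0\pmod{p_i}\}$ would be a recursive separator. The system that defines $C$ in Theorem \ref{th:DPRM} is as required.
\end{proof}

A group is {\em large} if a subgroup of finite index maps onto $F_2$. Examples are $\SL_2(\Z)$ and the fundamental groups of closed hyperbolic surfaces. Equations in these groups themselves are decidable, as they are in every hyperbolic group \cite{DG}.

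\begin{theorem}
Let $\Gamma$ be a finitely generated large group. No algorithm decides whether a finite system of equations with coefficients in $\Gamma$ is solvable in the profinite completion $\widehat\Gamma$, that is, in all finite quotients of $\Gamma$.
\end{theorem}
\begin{proof}
Let $\Gamma_1\leq\Gamma$ have finite index and map onto $F_2$, and let $b_1,b_2\in\Gamma_1$ be preimages of $a_1,a_2$. The open subgroup $U=\widehat\Gamma_1$ of $\widehat\Gamma$ maps onto $\F_2$, and $a_i\mapsto b_i$ defines a section. So a system $\Sigma(a_1,a_2,\bar x)$ is solvable in $\F_2$ if and only if $\Sigma(b_1,b_2,\bar x)$ is solvable in $U$.

By \cite[Theorems 1.2 and 1.3, and the deduction of Theorem 1.1]{NS1}, $U$ contains an open verbal subgroup $W$ of $\widehat\Gamma$ of finite width. Such a subgroup is Diophantine, and $U$ is a finite union of cosets of $W$ with representatives in $\Gamma$. Assign one of these cosets to each unknown in all possible ways. This produces, effectively in $\Sigma$, finitely many systems over $\Gamma$ such that $\Sigma$ is solvable in $\F_2$ if and only if one of them is solvable in $\widehat\Gamma$. Theorem \ref{th:main} completes the proof.
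\end{proof}

\end{document}
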